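# Non-uniqueness of weak solutions to the size-exclusion and Maxwell–Stefan systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions are not unique for two basic volume-filling cross-diffusion models: the size-exclusion system with at least six species and the Maxwell–Stefan system with at least eight. For an open set of positive coefficients and strictly positive Riemann data, there are two self-similar solutions, both smooth and positive for $t>0$. For these coefficients, on every bounded Lipschitz domain, a dense set of initial data has a continuum of entropy-dissipating weak solutions. Moreover, no finite volume scheme admits an error bound that is uniform on bounded sets of $BV$ data.

## 1. Introduction

Let $\Sigma=\{U\in[0,1]^N:\sum U_i=1\}$, let $\Sigma^\circ$ be its relative interior, and let $\mathsf T=\{\xi\in\mathbb R^N:\sum\xi_i=0\}$. Given coefficients $a_{ij}=a_{ji}>0$ for $i\ne j$, put
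$$(D_a(U)\xi)_i=\sum_{j\neq i}a_{ij}(U_j\xi_i-U_i\xi_j).$$
The size-exclusion and Maxwell–Stefan systems are
$$\partial_tU=\operatorname{div}J,\qquad J=D_a(U)\nabla U,\tag{SE}$$
$$\partial_tU=\operatorname{div}J,\qquad \nabla U=D_a(U)J,\qquad \textstyle\sum_i J_i=0.\tag{MS}$$
For $U\in\Sigma$, the map $D_a(U)$ is invertible on $\mathsf T$ (Lemma 11). Both systems therefore read $\partial_tU=\operatorname{div}(\mathbb D(U)\nabla U)$, with $\mathbb D=D_a^{\pm1}$ on $\mathsf T$.

Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain. A *weak solution* with datum $U^0$ and no-flux boundary conditions is a map $U:(0,\infty)\times\Omega\to\Sigma$, belonging to $L^2(0,T;H^1(\Omega))$ for all $T$, such that
$$\iint U\,\partial_t\varphi+\int U^0\varphi(0)=\iint(\mathbb D(U)\nabla U)\nabla\varphi\qquad\text{for all }\varphi\in C_c^\infty([0,\infty)\times\overline\Omega).$$

### Known results

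Weak solutions exist for every measurable $U^0:\Omega\to\Sigma$ [1, 2, 3]. Cancès and Gaudeul [4] proved that an entropy-diminishing finite volume scheme for (SE) converges to a weak solution along subsequences. Their Remark 2.3 points to uniqueness and error estimates as open problems. Uniqueness has also been open for (MS); see [10].

The available uniqueness theorems need extra assumptions.

- For (SE) with nearly equal coefficients, uniqueness was proved by Berendsen, Burger, Ehrlacher and Pietschmann [5] in one dimension. Seis and Winkler [6] developed a well-posedness theory for bounded data in this regime.
- Weak–strong uniqueness is due to Hopf and Burger [7] for (SE) and to Huo, Jüngel and Tzavaras [8] for (MS). Geltner, Heitzinger and Jüngel [9] relaxed the hypotheses on the strong solution.
- Georgiadis, Kim and Tzavaras [10] proved uniqueness for (MS) among weak solutions with bounded fluxes.
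- For regular data, Bothe [11] obtained unique global strong solutions of (MS) when $N=3$, and for special classes of coefficients when $N$ is larger.

Non-uniqueness was recently shown for a different class of models: hyperbolic–parabolic population systems with external drifts [12, 13]. To my knowledge, no example was known for (SE) or (MS).

### New results

Throughout, $N\ge6$ for (SE) and $N\ge8$ for (MS).

**Theorem 1.** *There is a nonempty open set of triples $(a,U^-,U^+)\in(0,\infty)^{N(N-1)/2}\times\Sigma^\circ\times\Sigma^\circ$ with the following property. There are two distinct smooth maps $V^1,V^2:\mathbb R\to\Sigma^\circ$ such that*
$$|V^k(y)-U^\pm|+|(V^k)'(y)|\le Ce^{-cy^2}\qquad(\pm y\ge0),$$
*and $W^k(t,x)=V^k(x_1/\sqrt{2t})$ solves the system for $t>0$, $k=1,2$.*

Fix such a triple. A datum is a *Riemann datum on a ball* if it equals $U^-$ on one half of the ball and $U^+$ on the other.

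**Theorem 2.** *Let $\Omega\subset\mathbb R^d$, $d\geq1$, be a bounded Lipschitz domain. If $U^0:\Omega\to\Sigma$ is a Riemann datum on some ball in $\Omega$, it has two weak solutions that differ at all small positive times. If it is a Riemann datum on infinitely many disjoint balls, it has a continuum of weak solutions. Such data are dense in $L^1(\Omega;\Sigma)$.*

All these solutions satisfy the entropy–entropy dissipation inequality (Section 5), so that inequality does not select among them.

**Corollary 3.** *Let $\Omega=(-1,1)$. There are $t_0,c_0,C_0>0$ with the following property. For every partition of $\Omega$ into finitely many intervals, there are two smooth positive data with total variation at most $C_0$ and identical cell averages, such that any corresponding weak solutions satisfy $\|U^1(t_0)-U^2(t_0)\|_{L^2}\ge c_0$.*

Thus any scheme that sees the datum only through its cell averages, such as that of [4], makes an error of at least $c_0/2$ on one of these data, however fine the mesh.

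The coefficients in our examples have very large ratios. We make no claim about fewer species or about uniqueness for continuous data.

### Method

We make some species much more dilute than others. In the limit, the abundant species form a fixed background for the dilute ones, and we design this background to create a positive feedback loop.

Deriving non-uniqueness from several self-similar solutions and then localizing follows the strategy of Jia and Šverák for Navier–Stokes [14]. Splitting a constant off the coefficients is borrowed from [4], and the shifted entropy of Section 5 appears in [10].

Notation is local to each of Sections 3–5. We write $\Phi$ for the standard normal distribution function.

## 2. Profiles and dilution

Fix $\delta>0$. Let $b$ be a real $n\times n$ matrix with zero diagonal, not necessarily symmetric. For $u\in\mathbb R^n$ put
$$p_i=\delta+(bu)_i,\qquad (D(u)\xi)_i=p_i\xi_i-u_i(b\xi)_i.$$
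Let $K=D^{-1}$ in the case (SE) and $K=D$ in the case (MS). We study
$$u'=K(u)J,\qquad J'=-yu'.\tag{1}$$
These are the equations for solutions $u(x_1/\sqrt{2t})$ when $D_a$ is replaced by $D$ and the sum constraints are dropped.

Call a state $u$ *stable* if all $p_i>0$ and the spectrum of $D(u)$ lies in the open right half-plane. If $b\ge0$ entrywise, every $u\ge0$ is stable. Indeed, for $u>0$, Gershgorin's theorem applied to $\operatorname{diag}(u)^{-1}D(u)\operatorname{diag}(u)$ shows that the eigenvalues have real part at least $\delta$. This extends to $u\geq0$ by continuity.

A *profile* is a solution of (1) on $\mathbb R$ through stable states such that, as $y\to\pm\infty$, $J\to0$ and $u$ tends to stable *end states* $u^\pm$.

**Lemma 4.** *(a) Consider a solution on $\mathbb R$ through stable states. Suppose that, along some sequences tending to $+\infty$ and to $-\infty$, $J$ is bounded and $u$ stays in a compact set of stable states. Then the solution is a profile. Every profile satisfies $|J|+|u'|+|u-u^\pm|\le Ce^{-cy^2}$ for $\pm y\ge0$.*

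*(b) The set of $(b,z)$ for which $z=(u(0),J(0))$ generates a profile is open. On this set, $\mathcal E_b(z)=(u^-,u^+)$ is real analytic in $(b,z)$, and its derivatives are the limits of those of $u(y)$ as $y\to\pm\infty$.*

*Proof.* Let $u_*$ be a stable limit point of $u$ along the sequence tending to $+\infty$. Choose a Hermitian inner product and $r,c>0$ such that $\operatorname{Re}\langle K\xi,\xi\rangle\ge2c|\xi|^2$ for all complex parameters and states within $2r$ of $(b,u_*)$. We may assume that the real ones among these are stable.

Suppose $|u(y_0)-u_*|<r$ and $|J(y_0)|<M$, with $y_0>0$. As long as $|u-u_*|<2r$, we have for $y\geq y_0$
$$|J(y)|\le Me^{-c(y^2-y_0^2)},\qquad |u(y)-u(y_0)|\le CM/y_0.$$
If $y_0$ is large, these bounds therefore hold for all $y\ge y_0$. The same argument applies at $-\infty$, which proves (a).

The conditions at $y_0$ persist under small complex perturbations of $(b,z)$. Thus $u(y)$ is holomorphic in $(b,z)$ and converges locally uniformly as $y\to\pm\infty$. This gives (b). ∎

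Put $m=J+yu$. Then $m'=u$, and for a profile $m-yu^\pm\to0$ as $y\to\pm\infty$. In the case (SE), the $i$th equation of (1) is
$$p_iu_i''+yu_i'-p_i''u_i=0,\qquad J_i=p_iu_i'-p_i'u_i.\tag{2}$$
With $c_i=u_i/p_i$, this is equivalent to
$$m_i'=p_ic_i,\qquad p_i^2c_i'=m_i-yp_ic_i.\tag{3}$$
In the case (MS), the $i$th equation is
$$m_i''=q_i'm_i-q_im_i',\qquad q_i=\delta y+(bm)_i,\qquad q_i'=p_i.\tag{4}$$
When $p_i$ and $q_i$ are taken from a given profile and frozen, we call this the *linear equation of species $i$*.

**Lemma 5.** *Every solution of the linear equation has end states $u_i^\pm$, and $m_i-yu_i^\pm\to0$. The map from solutions to end states is a linear isomorphism onto $\mathbb R^2$. If $u_i^\pm\ge0$ are not both zero, then $u_i>0$ on $\mathbb R$.*

*Proof.* Add a new species whose row in $b$ copies row $i$ and whose column is zero. It solves the linear equation and does not affect the other species. The given profile, extended by zero, is a profile of the enlarged system. By Lemma 4, all small solutions of the linear equation converge at a Gaussian rate. By linearity, all solutions do.

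Put $c_i=u_i$ in the case (MS). In both cases $(m_i,c_i)$ solves a $2\times2$ linear system with positive off-diagonal coefficients. Take a nonzero solution with $u_i^\pm\ge0$, and suppose $c_i(y_0)\le0$.

If $m_i(y_0)\le0$, both components remain nonpositive for $y\ge y_0$. Then $m_i$ is nonincreasing there and eventually negative, contradicting $m_i-yu_i^+\to0$. The case $m_i(y_0)\ge0$ is symmetric, using $y\to-\infty$. Hence $u_i>0$.

If both end states vanished, this would apply to the solution and to its negative. So the map to end states is injective, hence bijective. ∎

Call $b\ge0$ *graded* if each species has a level $k_i\in\{0,1,2\}$, level $0$ is nonempty, and
$$b_{ij}=0\ \text{ if }k_j>k_i,\qquad b_{ij}=b_{ji}\ \text{ if }k_j=k_i.$$
Call a profile *nondegenerate* if $\partial_z\mathcal E_b$ is invertible at it.

**Proposition 6.** *Suppose a graded $b$ has two distinct nondegenerate profiles with the same end states $u^\pm\ge0$, and $\sum_{k_i=0}u_i^-=\sum_{k_i=0}u_i^+$. Then the conclusion of Theorem 1 holds for every $N\ge n$.*

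*Proof.* By adding uncoupled constant species at level $0$, we may assume $n=N$. By the implicit function theorem, both profiles persist and remain distinct and nondegenerate under small changes of $(b,u^\pm)$. We make three such changes.

First, add a small positive constant to all end states. Second, for small $\nu>0$ put $\mu_i=\nu^{k_i}$, and replace the zero entries $b_{ij}$ with $k_j>k_i$ by $b_{ji}\mu_j/\mu_i=O(\nu)$. Now $\mu_ib_{ij}=\mu_jb_{ji}$ for all $i,j$. Third, change one end state at level $0$ by $O(\nu)$ so that $\mu\cdot u^-=\mu\cdot u^+$. Rescale $\mu$ so that this common value is $1$.

The symmetry of $\mu_ib_{ij}$ gives $\mu\cdot D(u)\xi=\delta\,\mu\cdot\xi$. By (1), $(\mu\cdot u)'$ is then a multiple of a Gaussian. Its integral is zero, so $\mu\cdot u\equiv1$ and $\mu\cdot J\equiv0$. By Lemma 5, $V_i=\mu_iu_i$ defines a map into $\Sigma^\circ$. Put
$$a_{ij}=\delta+b_{ij}/\mu_j.$$
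These coefficients are symmetric and positive, and on $\mathsf T$
$$D_a(V)=\operatorname{diag}(\mu)\,D(u)\operatorname{diag}(\mu)^{-1}.$$
So both profiles give solutions as in Theorem 1.

For any nearby triple $(a,U^-,U^+)$, repeat the last paragraph with $b_{ij}=(a_{ij}-\delta)\mu_j$ and $u_i^\pm=U_i^\pm/\mu_i$. ∎

In both constructions below, there is no coupling within level $0$ or within level $1$. We call these two levels the *background*. By Lemma 5, the background is uniquely determined by its end states and is nondegenerate.

With the background fixed, let $\mathcal E^{(2)}$ be the level-2 part of $\mathcal E_b$. Since $\partial_z\mathcal E_b$ is block triangular, it suffices to find **two regular points of $\mathcal E^{(2)}$ with the same nonnegative image**.

## 3. The size-exclusion system

Here two dilute species flow in opposite directions. Each must cross a thin layer in which it can move only by exchanging with the other. This mutual dependence allows two different flow rates.

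### 3.1 The background

Level $0$ consists of $L(y)=\Phi(-y/\sqrt\delta)$ and $L(-y)=1-L(y)$. Both solve (2) with $p=\delta$.

Level $1$ consists of $S(y)$ and $S(-y)$, where $S$ has end states $(1,1)$ and solves (2) with
$$p=\delta+\Lambda L,\qquad\Lambda=e^{h^2/(2\delta)}.$$

**Lemma 7.** *Fix $h>0$ and let $\delta\to0$. Then eventually $L\le S\le2$. Moreover, $S\to1-\mathbf 1_{(0,h)}$ almost everywhere, and $\int_{|y|>2h}|S'|\to0$.*

*Proof.* Since $pL''-p''L=\delta L''$, the function $L$ also solves the equation of $S$. So does $Z=S-L$, which has end states $(0,1)$ and is therefore positive. Reduction of order gives, for some $\kappa>0$,
$$Z(y)=\kappa L(y)\int_{-\infty}^y\frac{w}{L^2},\qquad w(y)=\exp\Big(-\int_0^y\frac{s\,ds}{p(s)}\Big)\le e^{-y^2/(2\Lambda+2\delta)}.$$
In particular, $Z(0)\le C\kappa e^{h^2/(4\delta)}$.

Fix $y\in(h/\sqrt2,h)$. For $s\geq0$ we have $\delta\log L(s)\to-s^2/2$. Hence $p\to\infty$ and $w\to1$ uniformly on $[0,y]$, and
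$$\delta\log\big(Z(y)/\kappa\big)\to y^2/2>h^2/4.$$
Thus $Z(y)>Z(0)$ for small $\delta$.

On $(0,\infty)$ we have $p''>0$, so by (2) every critical point of $Z$ there is a strict minimum. Hence $Z$ increases on $[y,\infty)$, and $Z(y)\le1$. Since $y$ may be arbitrarily close to $h$, it follows that $\limsup\delta\log\kappa\le-h^2/2$.

Consequently $Z(0)\to0$ and $Z(y)\to0$, and so $Z\to0$ uniformly on $[0,y]$. On $(-\infty,0]$, $Z$ is the product of the monotone functions $L$ and $Z/L$. Its supremum and variation there are therefore $O(Z(0))$.

Finally, for $y\ge h$,
$$pZ'-p'Z=\int_y^\infty sZ'(s)\,ds\ge h(1-Z(y)).$$
Integrate over $(y_1,y_2)$, where $h<y_1<y_2$. Since $p$ decreases,
$$h(y_2-y_1)(1-Z(y_2))\le2p(y_1)\to0.$$
So $Z\to1$ on $(h,\infty)$, where it is increasing. All the claims follow. ∎

### 3.2 The dilute pair

Put $\sigma=\sqrt{\pi/2}$ and $h=\sigma\alpha^2$, with $\alpha>0$ small. Level $2$ consists of $u=(u_1,u_2)$, with
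$$p_1=g_1+\alpha u_2,\quad p_2=g_2+\alpha u_1,\qquad g_1=\delta+S(-y),\quad g_2=\delta+S(y).$$
This is a graded system with six species. In the variables of (3),
$$p_1=\frac{g_1+\alpha c_2g_2}{1-\alpha^2c_1c_2},\qquad p_2=\frac{g_2+\alpha c_1g_1}{1-\alpha^2c_1c_2}.\tag{5}$$

As coordinates for the initial value, use $\zeta=(c_1,c_2,j_1,j_2)$, where $c_i$ stands for $c_i(0)$ and $j_i=\sigma m_i(0)$. Let $\zeta$ range over small disjoint closed balls around
$$\zeta^1=(1,1,-1,1),\qquad\zeta^2=\tfrac12\zeta^1.$$

**Lemma 8.** *Let $\alpha\to0$, with $\delta=\delta(\alpha)$ sufficiently small. Then all these $\zeta$ generate profiles, and $\mathcal E^{(2)}=(u_1^-,u_1^+,u_2^-,u_2^+)$ converges uniformly to*
$$\mathcal F(\zeta)=\big(c_1-j_1(1+c_2^{-2}),\ \ c_1+j_1,\ \ c_2-j_2,\ \ c_2+j_2(1+c_1^{-2})\big).$$

*Proof. Inner region $|y|\le2h$.* Work in the box $\frac14\le c_i\le4$, $|m_i|\le4$. Since $g_1+g_2\ge1$, (5) gives $p_i\ge\alpha/4$.

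For fixed $\alpha$, the vector field (3) is therefore Lipschitz on the box, uniformly in $\delta$. By Lemma 7 it converges in $L^1(dy)$, uniformly on the box, as $\delta\to0$. By Gronwall's inequality we may replace $g_1,g_2$ by $1-\mathbf 1_{(-h,0)}$ and $1-\mathbf 1_{(0,h)}$, at the cost of an arbitrarily small error.

After this replacement, $p_2=\alpha c_1(1+O(\alpha))$ on $(0,h)$ and $p_1=\alpha c_2(1+O(\alpha))$ on $(-h,0)$. In all other cases $p_i=1+O(\alpha)$. Integrating (3) gives, up to $O(\alpha)$,
$$u(2h)=\Big(c_1,\ c_2+\frac{j_2}{c_1^2}\Big),\qquad u(-2h)=\Big(c_1-\frac{j_1}{c_2^2},\ c_2\Big),\qquad \sigma J(\pm2h)=(j_1,j_2).$$
The same integration shows that the solution stays inside the box.

*Outer region $y\ge2h$.* Here $g_i=1+o(1)$ and $\|g'\|_{L^1}=o(1)$. As long as $|u|\le10$, the state is stable, and (2) gives
$$u'=J+e,\qquad|e|\le o(1)|J|+C|g'|.$$
From $J'=-yJ-ye$ we obtain
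$$J(y)=e^{-(y^2-4h^2)/2}J(2h)-\int_{2h}^yse^{-(y^2-s^2)/2}e(s)\,ds.$$
Since $\int_s^\infty se^{-(y^2-s^2)/2}dy\le1$, the last term has $L^1$ norm at most $\|e\|_{L^1}$. Absorbing it gives $\|J\|_{L^1}\le C$ and $\|e\|_{L^1}=o(1)$. Hence
$$u(y)=u(2h)+J(2h)\int_0^ye^{-s^2/2}ds+o(1).$$
In particular, $|u|$ never reaches $10$.

The region $y\le-2h$ is treated in the same way. Since $J\in L^1$, Lemma 4(a) shows that the solution is a profile. Its end states are $u^\pm=u(\pm2h)\pm\sigma J(\pm2h)+o(1)$. ∎

Now $\mathcal F(\zeta^1)=\mathcal F(\zeta^2)=(3,0,0,3)$. At $\zeta=(c,c,-c,c)$, eliminating $j_1$ and $j_2$ gives
$$|\det\mathcal F'|=|(2+c^{-2})^2-4c^{-4}|.$$
This equals $5$ at $c=1$ and $28$ at $c=\frac12$.

Shrink the balls so that $\mathcal F$ is injective on each. For small $\alpha$, stability of the Brouwer degree shows that $\mathcal E^{(2)}$ attains every value near $(3,0,0,3)$ in both balls. By Sard's theorem, we can choose such a value that is regular and has positive entries. Proposition 6 now proves Theorem 1 for (SE). ∎

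## 4. The Maxwell–Stefan system

Here the background drags two dilute species through each other in opposite directions. Each piles up against a cushion formed by another species. The pressure needed to hold the piles in place turns out not to be monotone in their position.

We name each species by its function $m_i$ in (4), so its end states are its slopes at $\pm\infty$. If the left end state is $0$ and the right one is nonnegative, Lemma 5 and (4) give
$$m\ge0,\qquad m'\ge0,\qquad m'+qm=2\int_{-\infty}^yq'm\ge0.\tag{6}$$

Let $\ell$ be large, put $\varepsilon=1/\ell$, and let $\delta\le e^{-2\ell}$ be small depending on $\ell$. In this section, $c$, $C$ and the constants in $O(\cdot)$ are absolute.

### 4.1 The system and its background

The eight species are $R,R^*$ at level $0$, $S,S^*$ at level $1$, and $P,B,P^*,B^*$ at level $2$. With $\gamma=\sqrt{2\pi\delta}$, set
$$\begin{aligned}
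q_R&=\delta y,& q_S&=\delta y+(1-\delta)R+(1-\delta+\ell\gamma)R^*,\\
q_B&=\delta y+P^*,\qquad& q_P&=Q+\varepsilon P^*+B^*,\qquad Q:=\delta y+\gamma R+S.
\end{aligned}$$
The other four coefficients are obtained by exchanging starred and unstarred species. This defines a graded matrix $b$.

A solution is *symmetric* if $X^*(y)=-X(-y)$ for $X=R,S,P,B$. This holds whenever it holds for the values and first derivatives at $y=0$.

Let $\Psi(y)=\int_{-\infty}^y\Phi$, which solves $\Psi''=\Psi-y\Psi'$. We take the symmetric background in which
$$R(y)=\delta^{-1/2}\Psi(\sqrt\delta y),$$
and $S$ has left end state $0$ and is normalized by $S(\ell)=\Psi(0)$.

We have $R+R^*=y$ and $\gamma R(0)=1$. As $\delta\to0$, $\gamma R\to1$ in $C^1_{\rm loc}$. Hence
$$q:=q_S=y+\ell\gamma R^*\longrightarrow y-\ell\quad\text{in }C^1_{\rm loc}.$$
We may assume $1\le q'\le2$ and $|q(\ell)|\le1$.

By (6), $S(y)\le Ce^{-(y-\ell)^2/4}$ for $y\le\ell$, and then $S'(\ell)\le C$. The solutions of the limiting equation are spanned by $y-\ell$ and $\Psi(y-\ell)$. It follows that $S\to\Psi(\cdot-\ell)$ in $C^1_{\rm loc}$.

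Moreover, $S'\le C$ on all of $\mathbb R$. For $y\le\ell-1$ this holds because $q\le0$, so $S''\ge0$. On $[\ell-1,\ell+2]$ it follows from the convergence. For $y\ge\ell+2$ we have $q\ge1$ and
$$\big((S'+qS)/q^2\big)'=-2q'S'/q^3\le0.$$
Thus $S\le Cq$ there, and so $S''\le q(2C-S')$, which bounds $S'$.

We can therefore fix $\delta$ so that
$$\delta\le Q'\le C\ \text{ on }\mathbb R,\qquad1\le Q(0)\le2,$$
$$|Q-1-\Psi(\cdot-\ell)|+|Q'-\Phi(\cdot-\ell)|\le e^{-4\ell}\quad\text{on }[-2\ell,2\ell].\tag{7}$$
In particular,
$$Q'(y)\le C\min\{1,e^{3(y-\ell)}\}\qquad(y\ge0).\tag{8}$$

### 4.2 Two weights

We need a solution $\eta\geq0$ of $\eta'=\eta^2+Q\eta-2Q'$ on $[0,\infty)$. The solution vanishing at $Y$ satisfies, on $[0,Y]$,
$$\eta(y)=2\int_y^YQ'(s)\exp\Big(-\int_y^s(Q+\eta)\Big)ds.$$
It lies in $[0,C]$ and increases with $Y$. Let $\eta$ be the limit as $Y\to\infty$. It satisfies the same formula with $Y=\infty$.

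Put $\psi(y)=\exp(-\int_0^y\eta)$ for $y\ge0$, and $\psi=1$ for $y<0$. On $(0,\infty)$ we have $\psi''=Q\psi'+2Q'\psi$, and
$$\eta(y)\le Ce^{y-\ell},\qquad \eta(y)\ge ce^{y-\ell}\ \text{ if }y\le\ell,\qquad\psi(y)\ge ce^{-(y-\ell)_+/2}.\tag{9}$$

The first bound follows from $Q\ge1$ and (8). For the second, restrict the integral to $s\in[\ell,\ell+1]$ and use $\int_0^{\ell+1}(Q-1+\eta)\le C$. For the third, combine the first bound with $\eta\le C/Q$, which gives $\eta\leq\frac12$ once $y-\ell$ exceeds an absolute constant.

The second weight is
$$\chi(y)=\int_0^\infty te^{-\sqrt\delta yt-t^2/2}\,dt\qquad(y\ge0).$$
It satisfies $\chi(0)=1$, $\;-C\sqrt\delta\le\chi'<0$, and $\chi''=\delta y\chi'+2\delta\chi$.

### 4.3 Balance of forces

Consider a symmetric profile in which $P$ and $B$ have left end state $0$ and nonnegative right end states. Put
$$A(y)=P(-y),\qquad F=AB'-A'B,\qquad\tilde F(y)=F(-y),\qquad G=AP'-A'P.$$
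These functions are nonnegative, and $G$ is even.

Define $I=P'+QP$ and $H=B'+\delta yB$. Equation (4) becomes
$$I'=2Q'P+\varepsilon G+\tilde F,\qquad H'=2\delta B+F.\tag{10}$$
Both $I$ and $H$ vanish at $-\infty$ and are nondecreasing. On $(0,\infty)$, the equations for the weights give
$$(\psi I-\psi'P)'=\psi(\varepsilon G+\tilde F),\qquad(\chi H-\chi'B)'=\chi F.\tag{11}$$

Let $\lambda$ and $\Pi$ be the limits of the two brackets at $+\infty$. We say that the profile has *type* $(\lambda,\Pi)$.

The type is a rescaling of the right end states. Indeed, each bracket is a positive linear combination of the function and its derivative. It is constant along solutions of (4) with $q=Q$ or $q=\delta y$, respectively. Compare $P$ with the solution for $q=Q$ that has end states $(0,1)$, and compare $B$ with the solution $y$. This gives
$$\lambda=w_0P'(+\infty),\qquad\Pi=B'(+\infty),$$
where $w_0>0$ depends only on the background.

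If $\lambda,\Pi\le1$, then (10) and (11) imply
$$\psi(P+P')\le1,\quad\chi H-\chi'B\le1\quad(y\ge0),\qquad\quad I,H\le1\quad(y\le0).\tag{12}$$

We parametrize symmetric solutions by $z=(P,P',B,B')(0)\in\mathbb R^4$.

**Lemma 9.** *The profiles with type in $[0,1]^2$ form a compact subset of $\mathbb R^4$.*

*Proof.* By (6) and (12), $P,P',B,B'$ are locally bounded, uniformly over these profiles. So any sequence has a subsequence converging to a solution on $\mathbb R$ that satisfies the inequalities in (6). Its states are nonnegative, hence stable. By continuity of $\mathcal E$, it suffices to show that this limit is a profile.

For $y\le0$ we have $q_P,q_B\le2+\delta y$. By (6), $P$ and $B$ decay at a Gaussian rate at $-\infty$. Since they are monotone, $u_j$ and $yJ_j$ are integrable on $(1,\infty)$ for $j=P^*,B^*$.

Now let $i=P$ or $B$. Then $k=(bJ)_i$ satisfies $yk\in L^1(1,\infty)$. With $v=m_i/y=u_i+J_i/y$, equation (1) gives
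$$v'=-J_i/y^2,\qquad J_i'=-yp_iJ_i+k(yv-J_i).$$
For $y\ge1$, therefore,
$$(|v|+|J_i|)'\le(y^{-2}+y|k|)(|v|+|J_i|).$$
So $u_i$ and $J_i$ are bounded on $(1,\infty)$. Lemma 4(a) and symmetry finish the proof. ∎

The next estimate is the key step. The point $x$ marks the position of the pile.

**Lemma 10.** *Suppose a profile has type $(\lambda,\Pi)\in[0,1]^2$ with $\max(\lambda,\Pi)\ge\frac34$. Suppose $B(x)=4$ at $x=\ell-s$, where $0\le s\le\ell/2$. Then, for large $\ell$,*
$$\varepsilon(ce^{-s}-Ce^{-2s})-C\varepsilon^2\ \le\ \Pi-\lambda+2\varepsilon\lambda^2\ \le\ C\varepsilon e^{-s}+C\varepsilon^2.$$

*Proof. Step 1: decay beyond $x$.* Let $\omega(y)=\min\{1,e^{-2(y-x)}\}$. For $y\ge x$,
$$q_P(-y)\le Q(0)-B(y)\le-2,$$
so (6) gives $A'\le-2A$. Since $A(0)\le1$, we obtain $A\le\omega$ on $[0,\infty)$.

Because $I$ is nondecreasing, for $y\ge0$ we have
$$I(-y-1)\le\int_{-y-1}^{-y}I\le3A(y),\qquad\int_y^\infty F\le I(-y)\le C\omega(y).\tag{13}$$
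By (9) and (12),
$$P+P'\le Ce^{(y-\ell)_+/2}\qquad(y\ge0).\tag{14}$$
Hence
$$\int_{\mathbb R}G=2P(0)^2+4\int_0^\infty AP'\le 2+4P(x)+4\int_x^\infty\omega P'\le C.$$

Integrate (10) over $(-\infty,0)$ and (11) over $(0,\infty)$. This gives
$$\lambda=\int_{\mathbb R}\psi(\varepsilon G+\tilde F)+\Big[\eta(0)P(0)+2\int_{-\infty}^0Q'P\Big],$$
$$\Pi=\int_{\mathbb R}F+\Big[2\delta\int_{-\infty}^0B-\chi'(0)B(0)-\int_0^\infty(1-\chi)F\Big].$$
The first square bracket is $O(e^{-\ell})$, by (7), (9) and $A\le\omega$.

For the second, (6) gives $B\le4e^{-\delta y^2/2}$ on $(-\infty,0]$, and (13) gives $\int_0^\infty yF\le C\ell$. So it is $O(\ell\sqrt\delta)$. Thus
$$\lambda=\int_{\mathbb R}\psi(\varepsilon G+\tilde F)+O(e^{-c\ell}),\qquad\Pi=\int_{\mathbb R}F+O(e^{-c\ell}).\tag{15}$$
Since $\max(\lambda,\Pi)\ge\frac34$, it follows that $\int_{\mathbb R}F\ge\frac12$.

*Step 2: $F$ is concentrated near $x$.* We have
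$$20H(x-20)\le\int_{x-20}^xH\le4+80\delta\ell\le5.$$
So $\int_{-\infty}^{x-20}F\le\frac14$ by (10), and hence $\int_{x-20}^\infty F\ge\frac14$. Now (13) yields
$$A(y)\ge\tfrac1{12}\qquad\text{for }y\le x-21.\tag{16}$$
On this half-line, (6) gives $B'\ge(A-\delta y)B\ge B/13$. Since $x\ge\ell/2$,
$$\int_{-\ell/4}^\infty\tilde F\le H(\ell/4)\le2B(\ell/4+1)=O(e^{-c\ell}).\tag{17}$$
Recall that $\psi=1$ on $(-\infty,0]$. Subtracting the two identities in (15) therefore gives
$$\lambda-\Pi=\varepsilon\int_{\mathbb R}\psi G+O(e^{-c\ell}).\tag{18}$$

*Step 3: evaluation of the integral.* Since $G$ is even, integration by parts gives
$$\int_{\mathbb R}\psi G=\int_0^\infty(1+\psi)G=2P(0)^2+2\int_0^\infty(1+\psi)AP'-\int_0^\infty\eta\psi AP.\tag{19}$$
We estimate the three terms in turn.

By (10), (11), (17) and the bounds of Step 1, $I=\lambda+O(\varepsilon)$ on $[-\ell/4,0]$. By (7), $P'+P=\lambda+O(\varepsilon)$ there. Since $0\le P\le1$ on this interval, solving this equation gives
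$$P(0)=\lambda+O(\varepsilon),\qquad P'(0)=O(\varepsilon).$$

On $(0,\infty)$, equation (10) and $Q\ge1$ give $P''+P'\le Q'P+\varepsilon G+\tilde F$. Multiply by the nonincreasing function $\omega$ and integrate. Using (8), (14) and (17), we obtain
$$\begin{aligned}
0\le\int_0^\infty AP'\le\int_0^\infty\omega P'&\le P'(0)+\int_0^\infty\omega Q'P+C\varepsilon\\
&\le Ce^{-2s}\int_{\mathbb R}e^{-2t}\min\{1,e^{3t}\}e^{t_+/2}\,dt+C\varepsilon\\
&\le Ce^{-2s}+C\varepsilon.
\end{aligned}$$

Finally,
$$ce^{-s}\le\int_0^\infty\eta\psi AP\le Ce^{-s}.$$
The upper bound follows from $\psi P\le1$, $A\le\omega$ and (9). For the lower bound, integrate over $[x-22,x-21]$. There $P\ge A\ge\frac1{12}$ by (16), and $\eta\psi\ge ce^{-s}$ by (9).

Inserting these three estimates into (18) and (19) proves the lemma. ∎

### 4.4 Two branches of profiles

With the constants of Lemma 10, fix $s$ so large that
$$2\theta:=ce^{-s}-Ce^{-2s}\in(0,1).$$
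Then take $\ell$ large, and put
$$x_1=\ell/2,\qquad x_2=\ell-s>x_1,\qquad\Pi_*=1-(2-\theta)\varepsilon.$$
Consider two paths of types, both ending at $(1,\Pi_*)$:

- $\Gamma_1$ is the segment from $(0,\Pi_*)$ to $(1,\Pi_*)$.
- $\Gamma_2$ consists of the segments from $(0,0)$ to $(1,0)$ and from $(1,0)$ to $(1,\Pi_*)$.

*No profile with type on $\Gamma_k$ has $B(x_k)=4$.* On $\Gamma_1$, Lemma 10 would give
$$\Pi_*\le\lambda-2\varepsilon\lambda^2+C\varepsilon^2\le1-2\varepsilon+C\varepsilon^2<\Pi_*.$$
On the first segment of $\Gamma_2$, we have $B\equiv0$ by Lemma 5. On the second, Lemma 10 would give
$$\Pi\ge1-2\varepsilon+2\theta\varepsilon-C\varepsilon^2>\Pi_*.$$

*The starting points.* By Lemma 5, the only profile of type $(0,\Pi)$ is $P=0$, $B=\Pi R$. At this profile, the variations of $P$ and $P^*$ solve their own linear equations. When these variations vanish, the variations of $B$ and $B^*$ also solve their own linear equations.

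So the derivative of the full map $\mathcal E^{(2)}$ is block triangular, and it is invertible by Lemma 5. The same then holds for its restriction to symmetric solutions,
$$\mathcal E^{\rm sym}:z\mapsto(P'(\pm\infty),B'(\pm\infty))\in\mathbb R^4.$$

*The degree argument.* The set of $z\in\mathbb R^4$ generating symmetric profiles is open. Let $\mathcal C$ be its connected component containing the profiles of type $(0,\Pi)$, $0\le\Pi\le1$. Put
$$\mathcal C_1=\{z\in\mathcal C:B(x_1)>4\},\qquad\mathcal C_2=\{z\in\mathcal C:B(x_2)<4\}.$$
The profile at the start of $\Gamma_k$ lies in $\mathcal C_k$. For $k=1$, this is because $R(0)=1/\gamma$ is large.

By Lemma 9 and the exclusion of $B(x_k)=4$, the profiles in $\mathcal C_k$ with type on $\Gamma_k$ form a compact set. Choose an open neighbourhood $O_k\Subset\mathcal C_k$ of this set.

The Brouwer degree of $\mathcal E^{\rm sym}$ on $O_k$ is constant along $\Gamma_k$, and it equals $\pm1$ at the starting point. Hence all end states close to those of type $(1,\Pi_*)$ are attained both in $O_1$ and in $O_2$.

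The Jacobian determinant of the full map $\mathcal E^{(2)}$ is real analytic on the connected set $\mathcal C$, and it is nonzero at $z=0$. Its zero set in $\mathcal C$ therefore has measure zero, and so does the image of that set under $\mathcal E^{\rm sym}$.

Choose nearby positive end states outside this image. We obtain regular points of $\mathcal E^{(2)}$ in $O_1$ and in $O_2$ with the same image. They are distinct: $B$ is increasing by Lemma 5, so $B(x_1)>4>B(x_2)$ is impossible. Proposition 6 now proves Theorem 1 for (MS). ∎

## 5. Bounded domains

Let $h_\kappa(U)=\sum_i(U_i+\kappa)\log(U_i+\kappa)$, and write $|\xi|_\kappa^2=\sum_i\xi_i^2/(U_i+\kappa)$.

**Lemma 11.** *There is $c>0$ such that, for all small $\kappa>0$, all $U\in\Sigma$ and all $\xi\in\mathsf T$,*
$$\xi\cdot h_\kappa''(U)D_a(U)^{\pm1}\xi\ge c|\xi|_\kappa^2.$$

*Proof.* Let $X=U+\kappa\mathbf 1$, so that $D_a(U)=D_a(X)-\kappa D_a(\mathbf 1)$. Since $\sum\xi_i=0$ and $\sum X_i\geq1$,
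$$\xi\cdot h_\kappa''D_a(X)\xi=\sum_{i<j}a_{ij}X_iX_j\Big(\frac{\xi_i}{X_i}-\frac{\xi_j}{X_j}\Big)^2\ge(\min a_{ij})\,|\xi|_\kappa^2.$$
Also $\kappa|\xi\cdot h_\kappa''D_a(\mathbf 1)\xi|\le C\sqrt\kappa\,|\xi|_\kappa^2$. This proves the bound for $D_a$, and hence its invertibility on $\mathsf T$.

For the inverse, write $\xi=D_a(U)\zeta$. Then $|\xi_i|\le C(|\zeta_i|+U_i|\zeta|)$, so $|\xi|_\kappa\le C|\zeta|_\kappa$. Apply the first bound to $\zeta$. ∎

A weak solution has $\partial_tU\in L^2(0,T;H^1(\Omega)')$. So $U\in C([0,T];L^2)$, and the chain rule applies to the smooth function $h_\kappa$. This has two consequences.

First, letting $\kappa\to0$ and using Fatou's lemma, every weak solution has $\nabla\sqrt{U_i}\in L^2$ and satisfies
$$\Big[\int_\Omega\sum_iU_i\log U_i\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int_\Omega\sum_{i:U_i>0}\frac{\nabla U_i\cdot J_i}{U_i}\le0\qquad(0\le t_1<t_2).$$

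Second, weak solutions are bounded in $L^2(0,T;H^1)\cap H^1(0,T;(H^1)')$, uniformly in the datum. Suppose the data of a sequence of weak solutions converge in $L^2$. By the Aubin–Lions lemma, a subsequence converges in $L^2((0,T)\times\Omega)$, for all $T$, to a weak solution with the limiting datum.

**Lemma 12.** *Let $W$ be one of the solutions in Theorem 1, and suppose the ball $B_{3r}$ centred at $0$ lies in $\Omega$. There are $k,C,s_0>0$ such that, for every weak solution $U$ and all $\tau>0$, $t\geq0$ with $s=t+\tau\le s_0$,*
$$\|U(t)-W(s)\|_{L^2(B_r)}^2\le Cs\Big(s+\tau^{-k}\|U(0)-W(\tau)\|^2_{L^2(B_{3r})}\Big).$$

*Proof.* Fix a small $\kappa$ and write $h=h_\kappa$. Put
$$Z=U(t)-W(s),\qquad g=h'(U)-h'(W),\qquad e=h(U)-h(W)-h'(W)\cdot Z.$$
Then $e$ is comparable to $|Z|^2$. For a Lipschitz weight $\phi\ge0$ supported in $B_{3r}$, the chain rule gives
$$\begin{aligned}
\frac d{dt}\int e\phi={}&\int e\,\partial_t\phi-\int\big(\mathbb D(U)\nabla U-\mathbb D(W)\nabla W\big):\nabla(\phi g)\\
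&+\int\phi\,\partial_sW\cdot\big(g-h''(W)Z\big).
\end{aligned}$$
We have $|\nabla W|^2+|\partial_sW|\le C/s$ and $g-h''(W)Z=O(|Z|^2)$. Moreover,
$$\mathbb D(U)\nabla U-\mathbb D(W)\nabla W=\mathbb D(U)\nabla Z+O(|Z|s^{-1/2}),$$
$$\nabla g=h''(U)\nabla Z+O(|Z|s^{-1/2}).$$
Lemma 11 and Young's inequality give, with $C_1$ independent of $\phi$,
$$\frac d{dt}\int e\phi\le\int e\,\mathcal R,\qquad\mathcal R=\partial_t\phi+C_1\Big(\frac{|\nabla\phi|^2}\phi+\frac\phi s\Big).$$

Take $\zeta\in C_c^\infty(B_{3r};[0,1])$ equal to $1$ on $B_{2r}$. For $s\le1$ set
$$\phi=s\zeta^2\min\{e^{\vartheta},s^{-k}\},\qquad\vartheta=\frac{(2r-|x|)_+^2}{8C_1s},\qquad k=C_1+2.$$
Then $\mathcal R\le C$ almost everywhere:

- Outside $B_{2r}$, $\phi=s\zeta^2$, so $\mathcal R$ is bounded.
- Inside $B_{2r}$, where the minimum is $s^{-k}$, we have $\mathcal R=(1-k+C_1)\phi/s\le0$.
- Inside $B_{2r}$, where the minimum is $e^\vartheta$, we have $\mathcal R=(1+C_1-\vartheta/2)e^\vartheta\le C$.

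Consequently,
$$\int e\phi\,\Big|_t\le Ct+C\tau^{-k}\|U(0)-W(\tau)\|_{L^2(B_{3r})}^2.$$
For small $s$ we have $\phi=s^{1-k}\ge1/s$ on $B_r$, which proves the lemma. ∎

**Proof of Theorem 2.** Let $U^0$ be a Riemann datum on each ball of a finite or countable disjoint family. On each ball, choose either $W^1$ or $W^2$, translated and rotated to match the interface.

For $\tau>0$, replace $U^0$ on each ball by the chosen solution at time $\tau$, and take a weak solution with this datum. As $\tau\to0$, these data converge to $U^0$ in $L^2$. So a subsequence of the solutions converges to a weak solution $U$ with datum $U^0$.

In each ball $B_{3r}$ of the family, Lemma 12 gives
$$\|U(t)-W(t)\|_{L^2(B_r)}\le Ct\qquad\text{for small }t,$$
where $W$ is the solution chosen there. On the other hand, $V^1\ne V^2$ and scaling give
$$\|W^1(t)-W^2(t)\|_{L^2(B_r)}\ge ct^{1/4}\qquad\text{for small }t.\tag{20}$$
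So different choices produce solutions that differ at all small positive times. Density follows because the balls can have arbitrarily small total volume. ∎

**Proof of Corollary 3.** Choose $x_0\in(-\frac14,\frac14)$ in the interior of a cell, and centre $W^1$ and $W^2$ at $x_0$. For each cell $E$, choose $\beta_E\in C_c^\infty(E)$ with integral $1$. Take the data
$$U^{0,1}=W^1(\tau),\qquad U^{0,2}=W^2(\tau)+\sum_E\beta_E\int_E\big(W^1(\tau)-W^2(\tau)\big).$$
They have the same cell averages.

We have $\int_{\mathbb R}(V^1-V^2)=0$, because $m'=u$ and $m-yu^\pm\to0$ for both profiles. Together with the Gaussian decay, this shows that the correction term is $O(e^{-c/\tau})$ in $C^1$, with constants depending on the partition.

For small $\tau$, both data therefore take values in $\Sigma^\circ$, and their total variation is at most $C_0=1+\max_j\int|(V^j)'|$. Apply Lemma 12 with $r=\frac14$. For small $\tau$, the term containing $\tau^{-k}$ is at most $\tau$. Together with (20), this gives
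$$\|U^1(t)-U^2(t)\|_{L^2}\ge c(t+\tau)^{1/4}-C(t+\tau)$$
for small $t+\tau$, with constants independent of the partition. Fix $t=t_0$ small and take $\tau\le t_0$. ∎
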